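\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Crit}{Crit}

\title{Critical points and ball decompositions of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Lusternik--Schnirelmann theorem, a smooth function on a closed connected manifold $M$ has at least $\cat(M)+1$ critical points. Partial converses were known when the category is large compared with the dimension, or after multiplying $M$ by a disk. We show that $M$ itself carries a smooth function with at most $\cat(M)+3$ critical points, unless it is an exotic $4$-sphere, and we give examples where at least $\cat(M)+2$ are needed. We also show that every closed connected manifold is covered by $\cat(M)+2$ balls.
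\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The \textit{category} $\cat(M)$ of a closed connected manifold $M$ is the least $k$ such that $M$ is covered by $k+1$ open sets that are null-homotopic in $M$. Lusternik and Schnirelmann \cite{LS} introduced it to estimate $\Crit(M)$, the least number of critical points of a smooth function on $M$, degenerate critical points being allowed. Their theorem is the inequality
$$\cat(M)+1\le\Crit(M),$$
and the converse problem is to decide how far from sharp it can be. For Morse functions on simply connected manifolds of dimension at least $6$, the analogous problem was solved by Smale \cite{Smale}. For arbitrary functions, Takens \cite{Takens} proved that $\Crit(M)\le\dim M+1$, with improvements for highly connected manifolds. Singhof \cite{Singhof} studied coverings and fillings by balls, and showed that $\cat(M)+1$ balls cover an $\ell$-connected $n$-manifold whose category is at least about $n/(2\ell+2)$. Cornea \cite{Cornea} obtained a stable converse: if $M$ is $2$-connected and $N$ is large, then $M\times D^N$ carries a function, regular, constant and maximal on the boundary, with at most $\cat(M)+2$ critical points. See \cite{CLOT} for an account of the subject. As far as we know, it has remained open whether the difference $\Crit(M)-\cat(M)$ is bounded over all closed manifolds. Our main result is that it is.

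\begin{Thm}\label{thm:crit}
If $M$ is a closed connected smooth manifold that is not an exotic $4$-sphere, then $$\Crit(M)\le\cat(M)+3.$$
\end{Thm}

There is no hypothesis on the dimension, the fundamental group or the orientability. For instance, every manifold of category $2$ has a function with at most five critical points. Exotic $4$-spheres, if they exist, satisfy $\Crit(M)\le5=\cat(M)+4$ by the bound of Takens. We will see that the constant $3$ cannot be replaced by $1$. We do not know whether it can be replaced by $2$.

The function in Theorem~\ref{thm:crit} is built from a \textit{ball decomposition} of $M$, that is, a covering by PL balls whose interiors are disjoint. Each ball accounts for one critical point. The main step is therefore the following statement.

\begin{Thm}\label{thm:balls}
Every closed connected PL manifold $M$ of dimension at least $6$ has a ball decomposition with at most $\cat(M)+3$ balls.
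\end{Thm}

If the balls may overlap, one of them can be saved. The resulting bound is within one of the obvious lower bound, including in the range of small category that Singhof's theorem does not reach.

\begin{Thm}\label{thm:cover}
Every closed connected smooth or PL manifold $M$ is covered by the interiors of $\cat(M)+2$ smooth or PL balls, respectively.
\end{Thm}

The idea behind Theorem~\ref{thm:balls} comes from the construction of multisections by Courte--Moussard--Ren--Zhou \cite{CMRZ}. They improve an arbitrary decomposition of a manifold into sectors by cutting a handle out of an intersection of sectors and handing it to the remaining ones, after putting its attaching sphere in good position with respect to an induced decomposition of lower dimension. The sectors that give up the handle have it in their boundary, so they are only dented and keep their topology \cite[\S3.3, Case~1]{CMRZ}. We use such transfers to kill all the topology of the sectors. Each sector receives a cone on its spine, after we have placed first the base of the cone, and then the cone itself, in the interfaces between the other sectors. There is room for this when the sectors and their pairwise unions have spines of small dimension, and two extra sectors are the price of arranging that. General position takes the place of the bridge positions of \cite{CMRZ}, and no theorem of that paper is needed.

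Several other ingredients have precedents. Sectors defined by coloring the vertices of a triangulation are used by Rubinstein--Tillmann \cite{RT}. Our coloring is a variant of the classical proof of the product inequality for the category \cite{Fox}, and is related to the Ostrand-type coverings used by Dranishnikov \cite{Dra09}. Lowering the dimension of the members of a categorical covering in order to engulf them is the strategy of \cite{Singhof}. The passage from balls to functions is due to Takens \cite{Takens} for smooth fillings; see also \cite{ST}. For other recent work on multisections, fillings and category, see \cite{Sadykov}.

\medskip
Section~\ref{sec:def_balls} fixes conventions and lists the standard facts that we quote. In Section~\ref{sec:crit}, we deduce Theorem~\ref{thm:crit} from Theorem~\ref{thm:balls}. Colorings and their sectors are introduced in Section~\ref{sec:def_sectors}, and are used in Section~\ref{sec:balls} to prove Theorems~\ref{thm:balls} and~\ref{thm:cover}. Section~\ref{sec:example} gives manifolds of category $2$ on which every function has at least four critical points. Section~\ref{sec:future} collects some consequences and questions.

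\section{Definitions: Balls}\label{sec:def_balls}
Throughout, $M$ is a closed connected manifold of dimension $n\ge1$, and $k=\cat(M)$, so that $1\le k\le n$. If $k=1$, then $M$ is a homotopy sphere: its fundamental group is free, its cup products over any field are trivial, and Poincar\'e duality applies. Our reference for PL topology is \cite{RS}. When $M$ is smooth, we fix a smooth triangulation, and all other triangulations of $M$ are linear subdivisions of it. We write $\Int(X)=X\setminus\partial X$ for a manifold $X$.

\subsection{Standard facts}
A pair $(X,A)$ is \textit{$\ell$-connected} if every map $(P,P_0)\to(X,A)$ from a compact polyhedral pair with $\dim P\le\ell$ is homotopic rel $P_0$ to a map into $A$. We use the following results.

\begin{enumerate}
\item[(GP)] \textit{General position} \cite[Chapter~5]{RS}, \cite[Chapter~6]{Zeeman}. Let $V$ be a compact PL $m$-manifold, $Q\subset V$ a compact polyhedron, and $(P,P_0)$ a compact polyhedral pair with $2\dim P<m$ and $\dim P+\dim Q<m$. A map $P\to V$ that restricts to a PL embedding of $P_0$ is homotopic rel $P_0$ to a PL embedding that sends $P\setminus P_0$ into $\Int(V)\setminus Q$.
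\item[(HC)] \textit{The $h$-cobordism theorem} \cite[Chapter~6]{RS}. A compact contractible PL manifold of dimension at least $6$ with simply connected boundary is a PL ball.
\item[(SB)] \textit{Smooth regular neighborhoods} \cite{Hirsch}. A PL ball in a smooth $n$-manifold has arbitrarily small neighborhoods that are smoothly embedded closed $n$-balls.
\end{enumerate}

\subsection{Ball decompositions}
\begin{Def}[Ball decomposition]
A \textit{ball decomposition} of $M$ is a decomposition $M=B_1\cup\cdots\cup B_r$ into PL $n$-balls with pairwise disjoint interiors.
\end{Def}

No condition is imposed on the way the balls meet. The following well-known lemma says that a dent does not change a manifold.

\begin{Lem}\label{lem:dent}
Let $W$ be a compact PL manifold, $E\subset\partial W$ a compact polyhedron, and $N$ a regular neighborhood of $E$ in $W$. Then $\overline{W\setminus N}$ is PL homeomorphic to $W$.
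\end{Lem}
\begin{proof}
By uniqueness of regular neighborhoods, we may take $N=N_0\times[0,1/2]$ in a collar $\partial W\times[0,1]$, where $N_0$ is a regular neighborhood of $E$ in $\partial W$. Then $\overline{W\setminus N}$ is a copy of $W$ with a collar attached along a codimension-$0$ submanifold of its boundary.
\end{proof}

\section{Critical points}\label{sec:crit}
Here $M$ is smooth, and we derive Theorem~\ref{thm:crit} from Theorem~\ref{thm:balls}. A ball decomposition gives a PL function that is constant on some disjoint balls and has no critical point elsewhere. We crush these balls to points and smooth the function. Dimensions below $6$ are treated separately at the end.

\subsection{Crushing cellular sets}
A compact subset of $M$ is \textit{cellular} if it has arbitrarily small neighborhoods that are smoothly embedded closed $n$-balls. The summation in the next proof is the usual device for constructing Lyapunov functions \cite{Conley}.

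\begin{Lem}\label{lem:crush}
Let $L_1,\cdots,L_r\subset M$ be disjoint cellular sets, with union $L$. Let $g\colon M\to\R$ be a Lipschitz function that is constant on each $L_j$, and let $\xi$ be a smooth vector field on $M\setminus L$. Suppose that every point of $M\setminus L$ has a neighborhood on which $dg(\xi)$ is almost everywhere bounded below by a positive constant. Then $\Crit(M)\le r$.
\end{Lem}
\begin{proof}
Fix $x\in M\setminus L$. We first find a smooth function $F_x$ on $M$, constant near each $L_j$, such that $dF_x(\xi)\ge0$ on $M\setminus L$, with strict inequality at $x$. After adding to $g$ a small multiple of a bump function supported near $x$, we may assume that $c=g(x)$ is not in the finite set $g(L)$. Choose $\delta>0$ so that the compact set $Z=\{|g-c|\le3\delta\}$ misses $L$. Convolving $g$ in charts and patching with a partition of unity gives a smooth function $h$ with $|h-g|<\delta$ on $M$ and $dh(\xi)>0$ on $Z$. Let $\chi\colon\R\to\R$ be smooth and nondecreasing, with $\chi'>0$ on $[c-\delta,c+\delta]$ and $\chi'=0$ outside $[c-2\delta,c+2\delta]$. Then $F_x=\chi\circ h$ is locally constant outside $Z$ and has the required properties.

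Next, write each $L_j$ as the intersection of smooth closed balls $D_{j,1}\supset D_{j,2}\supset\cdots$, each in the interior of the previous one, with the $D_{j,1}$ disjoint. By the disk theorem \cite{Palais}, the region between two consecutive balls is a smooth product. Hence $D_{j,1}\setminus L_j$ is diffeomorphic to $D_{j,1}$ minus an interior point $x_j$, by a diffeomorphism that is the identity near $\partial D_{j,1}$. We obtain a diffeomorphism
$$\kappa\colon M\setminus L\to M\setminus\{x_1,\cdots,x_r\}$$
that takes deleted neighborhoods of $L_j$ to deleted neighborhoods of $x_j$. Each $F_x\circ\kappa^{-1}$ is constant near each $x_j$, so it extends to a smooth function $G_x$ on $M$.

Choose points $y_1,y_2,\cdots$ such that the open sets $\{dF_{y_i}(\xi)>0\}$ cover $M\setminus L$. If the numbers $\epsilon_i>0$ decrease fast enough, then $G=\sum_i\epsilon_iG_{y_i}$ converges in the $C^\infty$ topology. Its derivative along $\kappa_*\xi$ is positive, so its critical points are among $x_1,\cdots,x_r$.
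\end{proof}

\subsection{From balls to functions}
\begin{Prop}\label{prop:function}
If $M$ has a ball decomposition with $r$ balls, then $\Crit(M)\le r$.
\end{Prop}
\begin{proof}
Let $B_1,\cdots,B_r$ be the balls, and put $E_j=B_j\cap(B_1\cup\cdots\cup B_{j-1})\subset\partial B_j$. Choose a triangulation $T$ in which all the $B_j$ and $E_j$ are full subcomplexes, and let $T'$ be its barycentric subdivision. Let $g\colon M\to\R$ be the function that is linear on the simplices of $T'$ and whose value at the barycenter of $\sigma\in T$ is $\min\{j\colon\sigma\subset B_j\}$.

Let $L_j$ be the union of the simplices of $T'$ on which $g$ is constantly $j$. It is spanned by the barycenters of the simplices of $B_j$ that do not lie in $E_j$. Thus $L_j$ is the closure of the complement in $B_j$ of the derived neighborhood of $E_j$. It is a PL ball by Lemma~\ref{lem:dent}, and it is cellular by (SB). The sets $L_j$ are disjoint; call their union $L$.

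A point $x\notin L$ is interior to a simplex of $T'$ on which $g$ is not constant. Take a vector at $x$, tangent to this simplex, along which $g$ increases, and extend it to a smooth vector field $\xi$ near $x$. Every $n$-simplex $\tau$ containing $x$ contains that simplex, so $d(g|_\tau)(\xi)>0$ near $x$. This condition on $\xi$ is convex. A partition of unity therefore gives a smooth vector field $\xi$ on $M\setminus L$ with $d(g|_\tau)(\xi)>0$ on $\tau\setminus L$ for every $n$-simplex $\tau$. The function $g$ is piecewise smooth, hence Lipschitz, and Lemma~\ref{lem:crush} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}
For $n\ge6$, combine Theorem~\ref{thm:balls} with Proposition~\ref{prop:function}. For $n\le k+2$, use the bound $\Crit(M)\le n+1$ of \cite{Takens}. Two cases remain.

\textbf{Case 1}: $k=1$ and $n\in\{4,5\}$.

Here $M$ is a homotopy sphere. It is standard by hypothesis if $n=4$, and because there are no exotic $5$-spheres if $n=5$. Hence $\Crit(M)=2$.

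\textbf{Case 2}: $k=2$ and $n=5$.

We need a function with at most five critical points. A closed manifold of dimension at least $3$ and category $2$ has free fundamental group \cite{DKR}. Let $H\subset M$ be a $1$-handlebody with one $0$-handle whose $1$-handles represent a free basis of $\pi_1(M)$, and put $W=\overline{M\setminus H}$. By general position, $\partial H$ and $W$ are connected, and $\pi_1(\partial H)\to\pi_1(W)\to\pi_1(M)$ are isomorphisms. An $\ell$-connected pair $(W,\partial W)$ with $\ell\le\dim W-4$ has a handle decomposition without handles of index at most $\ell$ \cite{Wall}. So $M$ is obtained from $H$ by attaching handles of index at least $2$, and we may assume that there is only one $5$-handle.

The attaching circles of the $2$-handles are null-homotopic in $M$, hence in $\partial H$. Homotopic links in a $4$-manifold are isotopic, so these circles can be moved off the $1$-handles. It follows that $M$ has a Morse function $g$ with at most five critical values, carrying respectively the minimum, the points of index $1$ and $2$, those of index $3$, those of index $4$, and the maximum.

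In each of the three middle critical levels, the set of regular points is connected. Indeed, it is diffeomorphic to the complement of a submanifold of codimension at least $2$ in a connected regular level: the one just below for indices $1,2,3$, and the one just above for index $4$. Through each critical point there passes a segment contained in its level, which is straight in a Morse chart. Joining these segments, we find a smoothly embedded arc in each middle level that contains all the critical points of that level. Lemma~\ref{lem:crush}, applied to these arcs, the two extrema and the gradient of $g$, gives $\Crit(M)\le5$.\qed

\section{Definitions: Sectors}\label{sec:def_sectors}
In this section and the next, $M$ is a PL manifold.

\subsection{Colorings}
A \textit{coloring} of $M$ is a triangulation together with a partition of its vertices into nonempty classes, called \textit{colors}. Adjacent vertices may have the same color. For a set $I$ of colors, let $K(I)$ be the full subcomplex spanned by the vertices with colors in $I$, and write $K_a=K(\{a\})$. Let $t_a\colon M\to[0,1]$ be the sum of the barycentric coordinates of the vertices of color $a$.

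\begin{Def}[Sectors]
The \textit{sector} of color $a$ is $X_a=\{x\in M\colon t_a(x)\ge t_b(x)\text{ for all }b\}$. For distinct colors $a,j$, we put
$$X_{aj}=X_a\cap X_j,\qquad A_{a,j}=\bigcup_{b\ne a,j}X_{ab}.$$
\end{Def}

The sectors cover $M$ and have disjoint interiors. The sets $X_{aj}$ are the \textit{interfaces}, and $A_{a,j}$ is the part of the boundary of $X_a$ that faces sectors other than $X_j$. The next lemma is standard; compare \cite[\S5]{Cohen}.

\begin{Lem}\label{lem:sectors}
Let $a\ne j$ be colors.
\begin{enumerate}[(1)]
\item $X_a$ is a regular neighborhood of $K_a$, and $\partial X_a=\bigcup_{b\ne a}X_{ab}$.
\item $X_{aj}$ and $A_{a,j}$ are compact $(n-1)$-manifolds, possibly empty, with union $\partial X_a$. Their intersection $\bigcup_{b\ne a,j}X_{aj}\cap X_b$ is the boundary of each of them.
\end{enumerate}
\end{Lem}
\begin{proof}
Form a derived subdivision by starring each simplex at an interior point where the functions $t_b$ of its colors all agree. Then $X_a$ is the simplicial neighborhood of $K_a$ in this subdivision, hence a regular neighborhood.

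The other assertions are local. Given $x\in M$, let $I$ be the set of colors $b$ with $x\in X_b$. For each $b\in I$, choose a vertex of color $b$ in the smallest simplex containing $x$. Adding to the barycentric coordinates of these vertices small numbers $y_b$ with $\sum y_b=0$ identifies a neighborhood of $x$ with an open subset of $F\times\{y\in\R^I\colon\sum y_b=0\}$, where $F$ is the locus near $x$ on which the $t_b$, $b\in I$, are equal. The polyhedron $F$ is a PL manifold, because its product with a Euclidean space is one. In this model, $X_a$ is the product of $F$ with the simplicial cone $\{y_a\ge y_b\text{ for all }b\in I\}$, and the $X_{ab}$ correspond to the facets of the cone.
\end{proof}

\subsection{Thin colorings}
\begin{Def}[Thin coloring]
A coloring has \textit{type $(p,q)$} if every simplex has at most $p$ vertices of any one color, and at most $q$ vertices of any two colors taken together. It is \textit{thin} if it has type $(p,q)$ for some $p,q$ with
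\begin{equation}\label{eq:thin}
p+q\le n,\qquad 2p+2\le n.
\end{equation}
It is \textit{categorical} if every $K_a$ is null-homotopic in $M$.
\end{Def}

\begin{Lem}\label{lem:connectivity}
Consider a coloring of type $(p,q)$, and colors $a\ne j$.
\begin{enumerate}[(1)]
\item The pairs $(X_a,\partial X_a)$ and $(M,M\setminus\Int(X_a))$ are $(n-p)$-connected.
\item The pairs $(X_a,A_{a,j})$ and $(X_{aj},\partial X_{aj})$ are $(n-q)$-connected.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $I$ be $\{a\}$ or $\{a,j\}$. For $x\in X_a\setminus K(I)$, put $\mu(x)=\max_{b\notin I}t_b(x)/t_a(x)\in(0,1]$. Multiply by $\lambda$ the barycentric coordinates of $x$ at the vertices with colors in $I$, renormalize, and let $\lambda$ decrease from $1$ to $\mu(x)$. This is a strong deformation retraction of $X_a\setminus K(I)$ onto $\bigcup_{b\notin I}X_{ab}$. When $I=\{a,j\}$, it preserves the ratio $t_j/t_a$, so it restricts to a strong deformation retraction of $X_{aj}\setminus K(I)$ onto $\partial X_{aj}$.

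It remains to move maps off $K(I)$ by general position. For $I=\{a\}$, we have $\dim K(I)\le p-1$, which gives (1). For $I=\{a,j\}$, the set $K(I)\cap X_a$ has dimension at most $q-1$ in the $n$-manifold $X_a$, and $K(I)\cap X_{aj}$ has dimension at most $q-2$ in the $(n-1)$-manifold $X_{aj}$. This gives (2).
\end{proof}

\section{Ball decompositions}\label{sec:balls}
We now prove Theorem~\ref{thm:balls}. In Section~\ref{sbsec:staircase}, we turn a covering by $k+1$ null-homotopic sets into a thin categorical coloring with at most $k+3$ colors. In Sections~\ref{sbsec:cones} and~\ref{sbsec:transfer}, we modify the sectors of such a coloring until they are balls, without changing their number. The theorem thus follows from two propositions.

\begin{Prop}\label{prop:coloring}
\leavevmode
\begin{enumerate}[(1)]
\item For every $p\ge1$, $M$ has a categorical coloring of type $(p,2p)$ with at most $k+1+\lfloor(n-k)/p\rfloor$ colors.
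\item If $k=2$ and $n=3w+2$ with $w\ge2$, then $M$ has a categorical coloring of type $(w+1,2w+1)$ with at most five colors.
\end{enumerate}
\end{Prop}

\begin{Prop}\label{prop:transfer}
If $n\ge6$ and $M$ has a thin categorical coloring with $r$ colors, then $M$ has a ball decomposition with $r$ balls.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
If $k=1$, then $M$ is a PL sphere by the generalized Poincar\'e conjecture, and two balls suffice. Let $k\ge2$ and $p=\lfloor n/3\rfloor$. Since $p\ge2$, we have $2p+2\le3p\le n$, so the coloring in Proposition~\ref{prop:coloring}(1) is thin. It has at most $k+3$ colors provided that $n-k<3p$. This holds unless $k=2$ and $n=3w+2$, in which case $w\ge2$. We then use Proposition~\ref{prop:coloring}(2), whose coloring is thin because $(w+1)+(2w+1)=n$ and $2(w+1)+2\le n$. In both cases, Proposition~\ref{prop:transfer} completes the proof.
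\end{proof}

\subsection{The staircase coloring}\label{sbsec:staircase}
We prove Proposition~\ref{prop:coloring}. Let $U_0,\cdots,U_k$ be null-homotopic open sets covering $M$. Choose a triangulation $T$ so fine that the closed star of each vertex $v$ lies in one of them, say $U_{i(v)}$. For a simplex $\sigma$ of $T$, let $i(\sigma)$ be the maximum of $i(v)$ over its vertices. Then $\sigma\subset U_{i(\sigma)}$, and $i(\sigma)\le i(\tau)$ whenever $\sigma$ is a face of $\tau$.

Let $s\colon\Z\to\Z$ be a function with $s(0)=0$ and $s(u+1)-s(u)\in\{0,1\}$ for all $u$. The function
$$\gamma(d,i)=i+s(d-i)$$
is nondecreasing in each variable, and satisfies $\gamma(d+1,i+1)=\gamma(d,i)+1$. We color the barycentric subdivision $T'$ by giving the barycenter of $\sigma$ the color $\gamma(\dim\sigma,i(\sigma))$. The colors lie between $\gamma(0,0)=0$ and $\gamma(n,k)=k+s(n-k)$, so there are at most $k+1+s(n-k)$ of them.

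Suppose that $\sigma$ is a proper face of $\tau$ and that $i(\sigma)<i(\tau)$. Then the color of $\tau$ is at least $\gamma(\dim\sigma+1,i(\sigma)+1)$, which exceeds the color of $\sigma$. Hence adjacent vertices of $T'$ with the same color have the same value of $i$. This has two consequences.
\begin{enumerate}[(i)]
\item On each component of $K_a$, the label $i$ is constant, so the component lies in $U_i$. Since $M$ is connected, the coloring is categorical.
\item In a simplex of $T'$, the vertices of color $a$ have a common label $i$. They are the barycenters of simplices whose dimensions are distinct elements of $i+s^{-1}(a-i)$.
\end{enumerate}

For (1), take $s(u)=\lfloor u/p\rfloor$, whose fibers have $p$ elements.

For (2), take $s(u)=u$ for $u\le0$ and $s(u)=\lfloor(u-1)/w\rfloor$ for $u\ge1$. Then $s(n-k)=s(3w)=2$, so there are at most five colors. The fiber $s^{-1}(0)$ is $\{0,\cdots,w\}$, and every other fiber has at most $w$ elements. By (ii), a color occurs at most $w+1$ times in a simplex of $T'$, and if it occurs $w+1$ times, then it occupies all the dimensions $i,\cdots,i+w$ for some $i\in\{0,1,2\}$. Any two of these three intervals overlap, because $w\ge2$. So at most one color occurs $w+1$ times in a given simplex, and the type is $(w+1,2w+1)$.\qed

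\subsection{Placing cones in the interfaces}\label{sbsec:cones}
The following lemma moves a polyhedron out of the interiors of all the pieces of a decomposition. It works in one piece at a time, so that general position is only ever applied in a manifold.

\begin{Lem}\label{lem:push}
Let $V$ be a compact PL $m$-manifold that is the union of finitely many compact $m$-submanifolds $V_a$ with disjoint interiors. Put $Y=\bigcup_{a\ne b}V_a\cap V_b$ and $A_a=V_a\cap Y$. Assume, for each $a$, that
\begin{enumerate}[(i)]
\item $A_a$ is an $(m-1)$-submanifold of $\partial V_a$, with $\partial V_a\subset A_a\cup\partial V$ and $\Int(A_a)\cap\partial V=\emptyset$;
\item $(V_a,A_a)$ is $\ell$-connected.
\end{enumerate}
Let $Q\subset V$ be a compact polyhedron and $(P,P_0)$ a compact polyhedral pair, with
$$\dim P\le\ell,\qquad2\ell<m-1,\qquad\ell+\dim Q<m-1.$$
Then every map $f\colon P\to V$ that restricts to a PL embedding of $P_0$ in $(Y\cap\partial V)\setminus Q$ is homotopic rel $P_0$ to a PL embedding $g$ with $g(P)\subset Y\setminus Q$ and $g^{-1}(\partial V)=P_0$.
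\end{Lem}
\begin{proof}
By (GP), we may assume that
\begin{equation}\label{eq:good}
f\text{ is a PL embedding},\qquad f(P)\cap Q=\emptyset,\qquad f^{-1}(\partial V)=P_0.
\end{equation}
For any such $f$ and any $a$, we have $f(P)\cap\partial V_a\subset A_a$. This follows from (i) at the points outside $\partial V$, and from $f(P_0)\subset Y$ at the others.

Fix $a$, and put $P_a=f^{-1}(V_a)$ and $P_a'=f^{-1}(\partial V_a)$. By (ii), the map $f|_{P_a}$ is homotopic in $V_a$, rel $P_a'$, to a map into $A_a$. By (GP) in the $(m-1)$-manifold $A_a$, we may take the latter map to be a PL embedding that sends $P_a\setminus P_a'$ into $\Int(A_a)\setminus Q$. Replace $f$ by this embedding on $P_a$, and leave it unchanged elsewhere. The set $P_a'$ contains both $P_0\cap P_a$ and the frontier of $P_a$ in $P$, so the new map is PL and homotopic to the old one rel $P_0$. It is injective, because $P\setminus P_a$ is mapped outside $V_a$. Thus \eqref{eq:good} still holds.

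The new image misses $\Int(V_a)$, and its intersection with $\Int(V_b)$ is unchanged for $b\ne a$. After one such step for each $a$, the image lies in $\bigcup_a\partial V_a$, and hence in $Y$.
\end{proof}

From now on, fix a thin categorical coloring of $M$, of type $(p,q)$ as in \eqref{eq:thin}. Let $CK_j$ be the abstract cone on $K_j$, with base $K_j$. We have $\dim K_j\le p-1$ and $\dim CK_j\le p$.

\begin{Lem}\label{lem:cones}
There are PL embeddings $\iota_j\colon CK_j\to M$, one for each color $j$, whose images $C_j$ have the following properties.
\begin{enumerate}[(1)]
\item The $C_j$ are pairwise disjoint.
\item $C_j\cap\Int(X_a)=\emptyset$ for all colors $j,a$.
\item $\iota_j^{-1}(X_j)=K_j$, and $\iota_j|_{K_j}\colon K_j\to X_j$ is homotopic to the inclusion.
\end{enumerate}
\end{Lem}
\begin{proof}
We construct the embeddings one after another, without changing the sectors. Let $j$ be the current color and $Q$ the union of the cones already constructed, so that $\dim Q\le p$.

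\textbf{Step 1}: the base.

Since $p-1\le n-p$, Lemma~\ref{lem:connectivity}(1) shows that the inclusion $K_j\subset X_j$ is homotopic to a map $K_j\to\partial X_j$. We apply Lemma~\ref{lem:push} to this map, with
$$V=\partial X_j,\quad V_a=X_{aj}\ (a\ne j),\quad m=n-1,\quad\ell=p-1,\quad(P,P_0)=(K_j,\emptyset),$$
and with $Q\cap V$ as the polyhedron to be avoided. Here $A_a=\partial X_{aj}$, so (i) holds by Lemma~\ref{lem:sectors}. Condition (ii) holds by Lemma~\ref{lem:connectivity}(2), since $n-q\ge p$. The numerical conditions follow from $2p-1<n-2$. We obtain a PL embedding
$$\iota\colon K_j\to\Big(\partial X_j\cap\bigcup_{\substack{a,b\ne j\\ a\ne b}}X_{ab}\Big)\setminus Q$$
that is homotopic in $X_j$ to the inclusion.

\textbf{Step 2}: the cone.

The coloring is categorical, so $\iota$ extends to a map $CK_j\to M$. Since $p\le n-p$, Lemma~\ref{lem:connectivity}(1) allows us to take this extension with values in $M\setminus\Int(X_j)$. We apply Lemma~\ref{lem:push} again, with
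$$V=M\setminus\Int(X_j),\quad V_a=X_a\ (a\ne j),\quad m=n,\quad\ell=p,\quad(P,P_0)=(CK_j,K_j).$$
This time $A_a=A_{a,j}$ and $\partial V=\partial X_j$. Conditions (i) and (ii) hold by Lemmas~\ref{lem:sectors} and~\ref{lem:connectivity}(2), and the numerical conditions follow from $2p<n-1$. Step~1 says exactly that the base is embedded in $(Y\cap\partial V)\setminus Q$. The lemma yields a PL embedding $\iota_j$ extending $\iota$, whose image lies in the interfaces, misses $Q$, and meets $X_j$ only along the base.
\end{proof}

\subsection{The transfer}\label{sbsec:transfer}
We prove Proposition~\ref{prop:transfer}. Choose a new triangulation of $M$ in which all the sectors $X_a$ and all the cones $C_j$ are subcomplexes. Let $N_j$ be the simplicial neighborhood of $C_j$ in its second derived subdivision. The $N_j$ are pairwise disjoint regular neighborhoods of the cones. We hand $N_j$ to the sector of color $j$, for all $j$ simultaneously:
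$$W_j=X_j\cup N_j,\qquad B_j=\overline{W_j\setminus\textstyle\bigcup_{i\ne j}N_i}.$$
Every $n$-simplex of the second derived subdivision lies in exactly one $B_j$. So the $B_j$ cover $M$ and have disjoint interiors, and it remains to show that they are balls. We examine separately what a sector receives and what it gives up.

\textbf{Step 1}: $W_j$ is a ball.

Put $V=M\setminus\Int(X_j)$. The set $N_j\cap V$ is a regular neighborhood of $C_j$ in $V$, and it meets $\partial V=\partial X_j$ in a regular neighborhood of $C_j\cap\partial V$. Hence $W_j$ is a PL $n$-manifold that collapses to $X_j\cup C_j$. After adding an outer collar, which does not change its PL type, $W_j$ is a regular neighborhood of $X_j\cup C_j$ in $M$.

By Lemma~\ref{lem:cones}(3), $X_j\cup C_j$ is the mapping cone of a homotopy equivalence $K_j\to X_j$. So $W_j$ is contractible.

The manifold $X_j$ is a regular neighborhood of $K_j$, so it is built from handles of index at most $p-1$. A regular neighborhood of $X_j\cup C_j$ is obtained from one of $X_j$ by attaching a handle of index $\dim\sigma\le p$ for each simplex $\sigma$ of $C_j$ that is not in $X_j$ \cite[Chapter~6]{RS}. Dually, $W_j$ is built on its boundary from handles of index at least $n-p\ge3$. Therefore $\partial W_j$ is simply connected, and $W_j$ is a ball by (HC).

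\textbf{Step 2}: $B_j$ is PL homeomorphic to $W_j$.

Put $E=W_j\cap\bigcup_{i\ne j}C_i$. The cones $C_i$ with $i\ne j$ miss $N_j$, and they miss $\Int(X_j)$ by Lemma~\ref{lem:cones}(2). Hence
$$E\subset\partial X_j\setminus N_j\subset\partial W_j.$$
The set $W_j\cap\bigcup_{i\ne j}N_i=X_j\cap\bigcup_{i\ne j}N_i$ is the second derived neighborhood of $E$ in $X_j$. It is disjoint from $N_j$, so it is also a regular neighborhood of $E$ in $W_j$. Lemma~\ref{lem:dent} gives $B_j\cong W_j$.

This proves Proposition~\ref{prop:transfer}, and with it Theorems~\ref{thm:balls} and~\ref{thm:crit}.\qed

\begin{Rmk}
In \cite{CMRZ}, handles are transferred one at a time, and a complexity decreases at each step. Here a transfer drills holes in the interfaces, which may destroy the connectivity provided by Lemma~\ref{lem:connectivity}(2). This is why all the cones are placed before any sector is changed.
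\end{Rmk}

\subsection{Coverings}
For Theorem~\ref{thm:cover}, the staircase coloring and engulfing are enough. We use the following case of Zeeman's engulfing theorem \cite[Chapter~7]{Zeeman}: in a closed connected PL $n$-manifold, a null-homotopic compact polyhedron of dimension $d$, with $d\le n-3$ and $2d\le n-2$, is contained in the interior of a PL $n$-ball.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
By (SB), it suffices to treat the PL case. If $n\le2$, three balls suffice. If $k=1$ and $n\ne4$, then $M$ is a PL sphere, and two balls suffice. In the remaining cases, $n\ge3$, and $p=\lfloor n/2\rfloor$ satisfies $n-k<2p$. Proposition~\ref{prop:coloring}(1) gives a categorical coloring with at most $k+2$ colors and with $\dim K_a\le p-1$. By Zeeman's theorem, each $K_a$ lies in the interior of a ball, and so does a small regular neighborhood of $K_a$. By uniqueness of regular neighborhoods, the sector $X_a$ also lies in the interior of a ball. Since the sectors cover $M$, so do these interiors.
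\end{proof}

\section{Manifolds of category \texorpdfstring{$2$}{2} that need four critical points}\label{sec:example}
The examples below show that Theorem~\ref{thm:crit} is within one of the best possible statement. They rest on the Berstein--Hilton complex of category $1$ that is not a suspension \cite{BH}. We adapt the cohomological argument that detects this to an arbitrary isolated critical point; for related restrictions on such points, see \cite{Dancer}. Cohomology has coefficients in $\F_3$.

\begin{Prop}\label{prop:example}
For every $n\ge15$, there is a closed connected smooth $n$-manifold $M$ with $\cat(M)=2$ and $\Crit(M)\ge4$.
\end{Prop}
\begin{proof}
Let $X=S^3\cup_\alpha e^7$, where $\alpha\in\pi_6(S^3)$ has order $3$. Then $\cat(X)=1$, and the Steenrod power $P^1\colon H^3(X)\to H^7(X)$ is nonzero \cite{BH}. Embed a finite $7$-complex homotopy equivalent to $X$ in $\R^n$, let $N$ be a smooth regular neighborhood of it, and let $M$ be the double of $N$. The folding map $\pi\colon M\to N$ gives a splitting $H^i(M)\cong H^i(N)\oplus H^i(N,\partial N)$, and $H^i(N,\partial N)\cong H_{n-i}(X)$ vanishes for $i\le7$. Hence
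\begin{equation}\label{eq:cohomology}
P^1\colon H^3(M)\to H^7(M)\text{ is nonzero},\qquad H^5(M)=0.
\end{equation}

\textbf{1. The category.} By Poincar\'e duality, $M$ has a nonzero cup product of classes of positive degree, so $\cat(M)\ge2$. Since $\cat(N)=1$, there is a continuous function $N\to[0,1]$ such that the sets where it is less than $1$ and greater than $0$ are both null-homotopic in $N$. Let $\lambda\colon M\to[0,1]$ be its composition with $\pi$. Let $\mu\colon M\to[0,1]$ be a continuous function such that $\{\mu<1\}$ and $\{\mu>0\}$ are open collar neighborhoods of the two halves of $M$. The map $\pi$ is a homotopy equivalence on each of these neighborhoods. So the intersection of $\{\lambda<1\}$ or $\{\lambda>0\}$ with $\{\mu<1\}$ or $\{\mu>0\}$ is null-homotopic in $M$. It follows that the three open sets
$$\{\lambda<1,\ \mu<1\},\qquad\{\lambda>\mu\}\sqcup\{\lambda<\mu\},\qquad\{\lambda>0,\ \mu>0\}$$
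are null-homotopic. They cover $M$, so $\cat(M)=2$.

\textbf{2. The critical points.} We have $\Crit(M)\ge3$. Suppose that $f\colon M\to\R$ has exactly three critical points: a global minimum $x_-$, a global maximum $x_+$, and a third point $x$. We use the deformation lemma for functions with finitely many critical points \cite[Chapter~I, Theorem~3.2]{Chang}: if there is no critical value in $(a,b)$, then $\{f\le a\}$ is a strong deformation retract of $\{f\le b\}$ minus the critical points of value $b$.

Since $M$ minus a point is connected, this lemma, applied to $f$ and to $-f$, shows that $f(x_-)<f(x)<f(x_+)$. It also shows that $Z=\{f\le f(x)\}$ is a deformation retract of $M\setminus\{x_+\}$, and that $Z\setminus\{x\}$ is contractible. By excision, for every open neighborhood $U$ of $x$ in $Z$,
$$H^i(U,U\setminus\{x\})\cong H^i(Z)\cong H^i(M),\qquad1\le i\le n-2.$$
As a retract of a manifold, $Z$ is locally contractible. So the direct limit of $H^i(U)$ over all $U$ vanishes for $i>0$. Let $R^*$ be the direct limit of the algebras $H^*(U\setminus\{x\})$. The coboundary maps give isomorphisms $R^i\cong H^{i+1}(M)$ for $1\le i\le n-3$, which commute with $P^1$.

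By \eqref{eq:cohomology}, there is a class $u\in R^2$ with $P^1u\ne0$. But $P^1u=u^3$ for every class of degree $2$, while $u^2\in R^4\cong H^5(M)=0$. This is a contradiction.
\end{proof}

\section{Remarks and future directions}\label{sec:future}
\subsection{Homotopy invariance}
Kundu and Rudyak \cite{KR} point out that it is not known whether $\Crit(M)$ is a homotopy invariant. Theorem~\ref{thm:crit} bounds the possible failure of invariance. It also turns every upper bound for the category into an existence theorem for functions. As an example, we take Dranishnikov's inequality $\cat(X)\le(\dim X+\operatorname{cd}\pi_1(X))/2$ for CW complexes \cite{Dra19}, where $\operatorname{cd}$ denotes cohomological dimension.

\begin{Cor}
Let $M$ be a closed connected smooth $n$-manifold that is not a homotopy $4$-sphere.
\begin{enumerate}[(1)]
\item If a closed smooth manifold $M'$ is homotopy equivalent to $M$, then $|\Crit(M)-\Crit(M')|\le2$.
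\item $\Crit(M)\le(n+\operatorname{cd}\pi_1(M))/2+3$.
\end{enumerate}
\end{Cor}

\subsection{The optimal constants}
For $n\ge6$, Propositions~\ref{prop:coloring}(1), \ref{prop:transfer} and~\ref{prop:function} give the more precise inequality
$$\Crit(M)\le k+1+\left\lfloor\frac{n-k}{\lfloor n/3\rfloor}\right\rfloor.$$
In particular, $\Crit(M)\le k+2$ as soon as $k>n-2\lfloor n/3\rfloor$. When the category is small, our argument needs three colors in every part of $M$, because a cone must avoid its own sector and travel between two others. This accounts for the gap between Theorem~\ref{thm:crit} and Proposition~\ref{prop:example}.

\begin{Que}
Does $\Crit(M)\le\cat(M)+2$ hold for every closed connected smooth manifold of dimension other than $4$?
\end{Que}

Proposition~\ref{prop:example} concerns functions, and says nothing about overlapping balls. The same gap of one therefore remains in Theorem~\ref{thm:cover}.

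\begin{Que}
Is every closed connected manifold of dimension other than $4$ covered by $\cat(M)+1$ balls?
\end{Que}

\end{document}
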